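\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\widetilde X}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\Fill}{fill}

\begin{document}
\title{Taut Foliations, L-Space Knots, and the L-Space Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
Let $K\subset S^3$ be any positive L-space knot. We prove that $r$-framed surgery on $K$ carries a co-oriented taut foliation for every $r<2g(K)-1$. Thus a surgery on an L-space knot carries such a foliation exactly when it is not an L-space. This was previously known for closures of positive braids. The main tool converts an action of a knot group on the line, commuting with a translation and with cyclic point stabilizers, into a taut foliation.

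\section{Introduction}

The following conjecture compares Floer homology, orderings and foliations.

\begin{conj}[The L-space Conjecture \cite{BGW,Juh}]\label{conj}
For an irreducible rational homology sphere $Y$, the following are equivalent:
\begin{enumerate}
\item $Y$ is not an L-space;
\item $\pi_1(Y)$ is left-orderable;
\item $Y$ carries a co-oriented taut foliation.
\end{enumerate}
\end{conj}

The implication $(3)\Rightarrow(1)$ is known \cite{OS04,Bow,KR}. We study its converse for Dehn surgeries.

A nontrivial knot $K\subset S^3$ is a \textbf{positive L-space knot} if some positive surgery on it is an L-space. In that case $S^3_r(K)$ is an L-space exactly when $r\ge 2g(K)-1$ \cite{OS11}, so one expects taut foliations for all smaller slopes. Roberts \cite{Rob} constructed them for $r<1$. Krishna obtained the full range for positive 3-braid closures \cite{K20}, and the range $r<g(K)+1$ for positive braids on more strands \cite{K25}. Nie \cite{Nie} recently obtained the full range for all positive braid closures. The last three constructions start from a braid diagram, and L-space knots need not be braid positive \cite{BK}. We remove the diagrammatic hypothesis.

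\begin{thm}\label{main}
Let $K$ be a positive L-space knot. For every rational $r<2g(K)-1$, the exterior $X_K$ carries a co-oriented taut foliation whose boundary consists of simple closed curves of slope $r$. Consequently $S^3_r(K)$ carries a co-oriented taut foliation transverse to the surgery core.
\end{thm}

The range of slopes is optimal. Allowing mirror images, we obtain:

\begin{cor}
In Conjecture \ref{conj}, $(1)\iff(3)$ for every Dehn surgery on every L-space knot in $S^3$. \qed
\end{cor}

\begin{example}
Baker and Kegel \cite{BK} showed that the hyperbolic L-space knot $o9\_30634$ is not the closure of a positive braid. By Theorem \ref{main}, each of its non-L-space surgeries carries a taut foliation.
\end{example}

\begin{rmk}
Positive braid closures that are not L-space knots lie outside Theorem \ref{main}; they are covered by \cite{Nie}. We make no claim about condition (2).
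\end{rmk}

Our foliations come from a group action. Write $\tau$ for the translation number of a homeomorphism of $\R$ that commutes with $x\mapsto x+1$. On an abelian group of such homeomorphisms, $\tau$ is a homomorphism.

\begin{thm}\label{action}
Let $X$ be the exterior of a nontrivial knot. Suppose that $\pi_1(X)$ acts on $\R$ by increasing homeomorphisms commuting with $x\mapsto x+1$, and that every point stabilizer is trivial or infinite cyclic. Then $X$ carries a co-oriented foliation $\F$, transverse to $\partial X$ and without closed leaves. The foliation $\partial\F$ has no Reeb annuli, and its slope is the kernel of $\tau$ on $H_1(\partial X;\R)$.
\end{thm}

To prove this, we find a surface in the universal cover that minimizes $\text{area}-N\chi$ for a large integer $N$. A counting argument shows that the envelopes of its translates form a lamination. For an L-space knot, we apply the theorem to Nielsen's action on the circle at infinity of the fiber, and get boundary slope $2g(K)-1$. Floer homology forces the Euler class of this foliation to be extremal, and this lets us shear it to any smaller positive slope.

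Several ingredients have precedents. Actions commuting with a translation appear in Thurston's slitherings \cite{T97}, and Li \cite{Li} passed from orders to foliations in Heegaard genus two by another method. Our area is a variant of that of Jaco and Rubinstein \cite{JR}, and we use the exchange and round-off technique of Meeks and Yau \cite{MY}. Minimizers that do not cross their translates are the subject of \cite{Ban,CL}. The count is an instance of the mass transport principle \cite{BLPS}. Testing a slope by gluing on a twisted $I$-bundle follows \cite{BC,BGH}. Massoni and Zung \cite{MZ} prove related interpolation results for boundary slopes using contact structures.

\subsection{Organization}
Section \ref{bg} collects the results we quote. Section \ref{found} develops the minimizing surfaces. Theorem \ref{action} is proved in Section \ref{pfaction}, and Theorem \ref{main} in Section \ref{pfmain}.

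\subsection{Conventions}
\begin{itemize}
\item The curve $p\mu+q\lambda$ has slope $p/q$.
\item Foliations are co-oriented and of class $C^0$.
\item A \textbf{closed leaf} is a compact leaf without boundary. A foliation is \textbf{taut} if every leaf meets a closed transversal. This is automatic for noncompact leaves, and for leaves meeting a boundary torus that has no Reeb annuli.
\item We write $\fr A$ for the topological frontier of $A$.
\end{itemize}

\section{Background}\label{bg}

\subsection{L-space knots}

\begin{thm}\label{facts}
Let $K$ be a positive L-space knot.
\begin{enumerate}
\item[(a)] $K$ is fibered \cite{Ni} and prime \cite{Krc}.
\item[(b)] If $K$ is a satellite, its companion is a positive L-space knot and its pattern is a closed braid \cite{HRW,BM}.
\item[(c)] The $(p,q)$-cable of $K$, with $p\ge2$ strands, is a positive L-space knot if and only if $q/p\ge 2g(K)-1$ \cite{Hed,Hom}.
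\item[(d)] For an integer $n>0$, $\dim\widehat{HF}(S^3_n(K))=n+2\max(0,2g(K)-1-n)$ \cite{OS11}.
\end{enumerate}
\end{thm}

The following is what the proof of $(3)\Rightarrow(1)$ establishes.

\begin{thm}[\cite{OS04,Bow,KR}]\label{red}
If a rational homology sphere $Y$ carries a taut foliation, and $\mathfrak s$ is the $\mathrm{Spin}^c$ structure of its tangent planes, then $\dim\widehat{HF}(Y,\mathfrak s)>1$.
\end{thm}

\subsection{Foliations}

\begin{thm}[\cite{Rob}; see {\cite[Theorem 1.4]{DR}}]\label{roberts}
For a nontrivial fibered knot, either every rational slope in $(-\infty,1)$ or every rational slope in $(-1,\infty)$ is realized by a taut foliation of the exterior whose boundary consists of closed curves.
\end{thm}

\begin{thm}[{\cite[Lemma 3.12, Theorems 4.2 and 5.1]{G83}}]\label{gabai}
Let $\Gamma$ be a connected taut sutured manifold with $R_+$ and $R_-$ nonempty. Then $\Gamma$ has a foliation tangent to $R_\pm$ and transverse to the sutures, with no Reeb annuli in the sutures, in which every leaf meets a closed transversal or a transverse arc joining $R_-$ to $R_+$. Decomposing along product disks and annuli preserves tautness in both directions.
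\end{thm}

We also use Denjoy blow-up of leaves \cite{G92}, Novikov's theorem, and the Roussarie--Thurston theorem \cite{T86,G00}. The last says that an incompressible surface whose boundary is transverse to a taut foliation can be isotoped to have only saddle tangencies.

\section{Foundations for Theorem \ref{action}}\label{found}

Throughout Sections \ref{found} and \ref{pfaction}, $G=\pi_1(X)$ acts as in Theorem \ref{action}, and $\X$ is the universal cover. Its interior is $\R^3$ and its boundary components are planes. The steps of the proof are:

\smallskip
\begin{tabular}{ll}
\emph{Sections \ref{energy}--\ref{exist}:}& Find a minimizer that is bounded below.\\
\emph{Sections \ref{standard}--\ref{overlap}:}& Study how two minimizers intersect.\\
\emph{Sections \ref{levels}--\ref{count}:}& Show that the envelopes of translates have no sharp corners.\\
\emph{Sections \ref{lam}--\ref{fillin}:}& Build a lamination and extend it to a foliation.
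\end{tabular}

\subsection{Define the energy}\label{energy}

Fix a continuous equivariant map $f\colon\X\to\R$. Since the action commutes with $x\mapsto x+1$, we have $|f(gx)-f(x)-\tau(g)|\le1$. Also, $f$ has bounded oscillation on sets of bounded diameter.

The group $\pi_1(\partial X)$ fixes no point, so it has a basis $\alpha,\beta$ on which $\tau>0$. Triangulate $X$ so that $\partial X$ is a grid with edges in the directions $\alpha$, $\beta$ and $\alpha+\beta$, and orient the boundary edges in these directions. Lift the triangulation to $\X$, and make every simplex regular with unit edges.

\begin{defn}
A \textbf{region} is a closed set $A\subset\X$ whose frontier $S$ is a properly embedded surface transverse to the triangulation, subject to the following boundary condition. The curves $S\cap\partial\X$ are normal, and $A$ meets each boundary edge in a terminal segment, possibly empty or the whole edge.
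\end{defn}

It follows that neither $A\cap\partial\X$ nor its complement in $\partial\X$ has a bounded component.

A \textbf{node} of $S$ is a point $p$ where $S$ meets an edge. Let $x_p$ be its signed distance from the midpoint of that edge. For a compact surface $S$, define its \textbf{area} and \textbf{energy} by
\[
a(S)=\sum_{p}(1+x_p^2)+\ve\cdot\operatorname{length}(S\cap\text{2-skeleton}),\qquad e(S)=a(S)-N\chi(S).
\]
We will choose large integers $N$, $m$, $\rho$ in this order, and then take $\ve$ small. The constants $c$, $C$ and those in $O(\cdot)$ may depend on $N,m,\rho$, but not on $\ve$.

\begin{defn}
A \textbf{minimizer} is a region whose frontier is normal and has no sphere components, and whose energy cannot be lowered by a compactly supported change to another region without sphere components.
\end{defn}

The arcs of a minimizer in the faces are straight. The \textbf{tilt} of an arc at a node $p$ is the cosine of its angle with the edge through $p$. Varying $x_p$ shows that $p$ is \textbf{balanced}:
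\begin{equation}\label{bal}
2x_p=\ve\sum(\text{tilts of the arcs at }p).
\end{equation}
Thus $x_p=O(\ve)$, and each tilt is $\pm\frac12+O(\ve)$, with sign determined by the normal type of the arc. Call two arcs \textbf{parallel} if they join the same two edges. A tilt increases smoothly as the far end of the arc moves in the positive direction, and decreases as $p$ does.

Subtracting the equations \eqref{bal} for two nodes $p,p'$ on one edge gives two comparison principles.

\begin{itemize}
\item[(H)] Let $j\ge2$. Suppose that $p,p'$ are $O(\ve^j)$ apart and balanced up to $O(\ve^j)$. Suppose that in every face the tilt at $p'$ is at least the tilt at $p$ minus $O(\ve^j)$. Then corresponding arcs are parallel, and their far ends are $O(\ve^{j-1})$ apart.
\item[(M)] Suppose that $p\ne p'$ are balanced and that corresponding arcs are parallel. Then in some face the far ends lie in the same order as $p,p'$, and are at least $c|x_p-x_{p'}|/\ve$ apart.
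\end{itemize}

Consider the segments of edges between consecutive nodes of $S$. Call two of them adjacent if they are the ends of a strip between parallel arcs in a face. A \textbf{fold} is a connected set of such segments.

\begin{lemma}\label{reg}
Let $S$ be the frontier of a minimizer.
\begin{enumerate}
\item[(a)] $S$ has no compact component.
\item[(b)] A fold has at most $N$ segments.
\item[(c)] The number of nodes on an edge is bounded in terms of $N$.
\item[(d)] Nodes on an edge are at least $\ve^{N+3}$ apart.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A compact component is closed and bounds a compact set. It can be deleted, lowering the energy.

(b) Given a tree of $N+1$ adjacent segments, join the two sheets by a tube surrounding the tree. This removes $2N+2$ nodes, lowers $\chi$ by $2$, and creates no sphere. So the energy drops by at least $2-O(\ve)$.

(c) By (a) and (b), every segment is within $N$ steps of a part of a face that is not a strip. Each face has at most four such parts.

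(d) Otherwise, repeated use of (H) contradicts (a) or (b).
\end{proof}

\subsection{Find a minimizer}\label{exist}

\begin{lemma}\label{existence}
The set of minimizers is compact under local convergence. After possibly reversing the orientation of $\R$, there is a nonempty minimizer $A_0$ on which $f$ is bounded below.
\end{lemma}

\begin{proof}
Give the vertices values within bounded distance of $f$, agreeing with $\tau$ up to a constant on each boundary plane. Interpolate linearly, take a generic superlevel set, and delete the compact components of its frontier. This gives a region $P$ that agrees with $\{f\ge0\}$ outside a slab $\{|f|\le C\}$.

Exhaust $\X$ by compact sets $K_n$, and let $\Sigma_n$ be the union of the noncompact components of $\fr P-K_n$. Consider regions without sphere components that agree with $P$ outside a compact set and whose frontier contains $\Sigma_n$. Their energies are bounded below, because every disk in the rest of the frontier meets $\partial\Sigma_n$. Choose $A_n$ within $1/n$ of the infimum. The usual normalization moves do not increase $e$, so we may assume that $A_n$ is normal away from $\Sigma_n$ and has no closed frontier components.

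If $\inf_{A_n}f$ is unbounded below, use $G$ to move a lowest point of $A_n$ into a fixed fundamental domain. If instead $f$ is unbounded above on the complements, reverse $\R$, pass to complements, and do the same. Otherwise leave the $A_n$ where they are. In every case, along a subsequence, $\Sigma_n$ leaves each compact set, $f$ is uniformly bounded below on $A_n$, and $A_n$ meets a fixed compact set.

The proofs of Lemma \ref{reg}(b),(c) apply far from $\Sigma_n$. So a further subsequence converges combinatorially, and its nodes converge.

No nodes collide in the limit. In a colliding group, the last node is free to move forward and the first is free to move backward. Their tilts are ordered, so near-minimality forces both nodes to be balanced with equal tilts. Their arcs therefore coincide. Continuing in this way contradicts (a) or (b). The term $x_p^2$ likewise keeps the nodes away from the vertices.

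Finally, a competitor for the limit can be transplanted into $A_n$. For large $n$, any sphere created in doing so has more than $2N$ nodes, so discarding it lowers the energy. Hence the limit is a minimizer. The same argument proves compactness.
\end{proof}

\subsection{Put the minimizers in standard position}\label{standard}

Set
\[
\rho=4m+6N+30,\qquad \delta=\ve^{\rho},\qquad \eta=\ve^{\rho/2},\qquad \gamma=\ve^{2m+N+6}.
\]
The \textbf{type} of a node is the $G$-orbit of the co-oriented combinatorial ball of radius $\rho+2$ about it in $S$. The number of types is bounded independently of $\ve$. By (M), nodes of the same type have the same position up to $O(\ve^{\rho+1})$.

For each type, take the position of one representative and move it into the region by a generic amount between $\delta$ and $2\delta$. Redraw every minimizer using these positions and straight arcs. Each node moves inward by between $\delta/2$ and $3\delta$, and remains balanced up to $O(\delta)$. \emph{From now on, minimizers are drawn in this way.}

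Only finitely many curves now occur on the boundary of a tetrahedron $\sigma$. To span them, choose a point of $\partial\sigma$ missing them all. Push the disks not containing this point into $\sigma$, with larger disks pushed deeper. Then no two disks meet in a closed curve, and disjoint curves bound disjoint disks. We do this equivariantly.

A \textbf{piece} is a component of $A\cap\sigma$, for a minimizer $A$. There are finitely many pieces modulo $G$, and every component of the intersection of two pieces meets $\partial\sigma$.

The resulting arrangement is generic, except that equally co-oriented parallel disks may share nodes, or coincide. When we intersect a minimizer with other sets, we first shrink it by an arbitrarily small amount to remove these coincidences. This changes unions only by a small isotopy, and changes their energy arbitrarily little.

Call the nodes and the crossing points of arcs \textbf{marks}. Let $C_0$ be large compared with the number of marks modulo $G$. By the pigeonhole principle, there are $\theta\in[c\ve^m,\ve^m]$ and $\zeta\in[c\ve^{N+4},\ve^{N+4}]$ such that:
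\begin{itemize}
\item no angle between two arcs lies in $[\theta/C_0,\theta)$;
\item no distance between two marks lies in $[\zeta/C_0,C_0\zeta]$.
\end{itemize}
The marks thus fall into \textbf{clusters} of diameter less than $\zeta/C_0$. A corner of a polygonal curve in a face is \textbf{sharp} if the curve turns through at least $\theta$ there. A hairpin is sharp, however thin.

\begin{lemma}\label{track}
Suppose that $\fr Y$ is made of parts of frontiers of minimizers and has no sharp corners. Then it meets the faces in normal arcs. If the frontier $S$ of a minimizer passes through a node of $\fr Y$ and does not cross $\fr Y$, then $S$ follows $\fr Y$ for $m-N-5$ steps, within distance $O(\ve^{N+4})$.
\end{lemma}

\begin{proof}
Each curve of $\fr Y$ in a face turns by $O(\ve^m)$ in total. So it is a nearly straight normal arc, and the nodes of $\fr Y$ are balanced up to $O(\ve^m)$. Since $S$ does not cross $\fr Y$, we can apply (H) repeatedly.
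\end{proof}

\subsection{Compare with immersed surfaces}

\begin{lemma}\label{compete}
Let $S$ be the frontier of a minimizer, and let $T$ be obtained by replacing a compact subsurface $R\subset S$ with a compact surface $R'$. Suppose that $T$ satisfies the boundary condition, and is embedded except along finitely many disjoint interior circles where two sheets cross. Then
\[
e(R')\ \ge\ e(R)-\eta\,\big(a(R)+a(R')\big)-\sum_{\Sigma}\big(2N-(1-\eta)a(\Sigma)\big)^+,
\]
where $\Sigma$ runs over the sphere components of $T$.
\end{lemma}

\begin{proof}
By Lemma \ref{reg}(d), a homeomorphism preserving the simplices returns $S$ to its original position while changing areas by a factor between $1-\eta$ and $1+\eta$. So it suffices to treat the original position, with $\eta=0$.

Put $E(T)=e(T)+\sum_\Sigma(2N-a(\Sigma))^+$. We make $T$ embedded without increasing $E$ by more than an arbitrarily small amount. Discarding the spheres then gives a competitor for $S$ of energy at most $E$.

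Suppose that some double circle bounds a disk of area less than $N$ in the abstract surface $T$. Take such a disk $\Delta$ of least area, and innermost among those. Its interior misses the double circles. Surger the other sheet along $\Delta$. This removes a double circle and changes $e$ by $2a(\Delta)-2N$.

Any disk in the other sheet with boundary $\partial\Delta$ has area at least $a(\Delta)$. So if a sphere splits off from a non-spherical component, it has area at least $2a(\Delta)$, and $E$ does not increase. If a sphere is split along disks of areas $a_1,a_2\ge a(\Delta)$, the conclusion follows from
\[
(a_1+a(\Delta)-2N)^++(a_2+a(\Delta)-2N)^+\le(a_1+a_2-2N)^+.
\]

Repeat until no such disk remains. Then cut and paste along all the remaining double circles, which preserves $a$ and $\chi$. A new sphere contains two disjoint disks bounded by these circles, so it has area at least $2N$.
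\end{proof}

\begin{cor}\label{disk}
Let $\Delta$ be an embedded disk in the interior of $\X$, transverse to $S$, with $\partial\Delta\subset S$ and $a(\Delta)<(1-\eta)N$. Then $\partial\Delta$ bounds a disk in $S$ of area at most $(1+3\eta)a(\Delta)$.
\end{cor}

\begin{proof}
By Lemma \ref{compete}, surgering $S$ along $\Delta$ must create a sphere. So $\partial\Delta$ bounds a disk $\Delta'\subset S$. Now apply the lemma with $R=\Delta'$ and $R'=\Delta$.
\end{proof}

\begin{lemma}\label{round}
In Lemma \ref{compete}, let $S=\fr A$, and suppose that $R'\subset\fr W$, where $\fr W$ bounds a union of minimizers. If $W$ is not a single minimizer, suppose that the corners of $T$ along $\partial R$ are convex corners of $A\cap W$. Suppose that one of these corners is sharp, and that $\fr W$ has no sharp corner in its cluster. Then a change near that cluster lowers the area of $T$ by at least $\gamma/O(\ve)$, and Lemma \ref{compete} still applies.
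\end{lemma}

\begin{proof}
Work within distance $\zeta$ of the cluster. By Lemma \ref{reg}(d), $S$ has just one sheet there, and each local component of $W$ is bounded by just one sheet. Consider the two legs of $T$ leaving the corner.

If both legs have length comparable to $\zeta$, cutting the corner saves at least $c\ve\zeta\theta^2$.

If both end on an edge within the cluster, they form an arc returning to that edge. Pushing it across the edge removes two nodes.

In the remaining case, one leg ends at a node $p$ in the cluster and the other is long. Each arc of $T$ from $p$ either stays on the sheet of $p$, or switches to one other sheet at the point where it crosses that sheet. That sheet meets the edge on one side of $p$, so all the switches change the tilt in the same direction. At least one changes it by $c\theta$ or more. After we straighten the arcs out to distance $\zeta$, equation \eqref{bal} therefore fails at $p$ by at least $c\ve\theta$. Moving $p$ by a small multiple of $\zeta\theta$ saves at least $c\ve\zeta\theta^2$.

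These changes create no triple points: either only two sheets are present, or the change pushes $T$ into the local component of $W$. Finally, $\ve\zeta\theta^2\ge c\gamma/\ve$.
\end{proof}

\subsection{Rule out small overlaps}\label{overlap}

\begin{prop}\label{pocket}
If $m$ is large in terms of $N$, then for any minimizers $A,A'$, no component $Q$ of $A\cap A'$ lies in a compact subset of the interior of $\X$ whose frontier has area at most $2N+1$.
\end{prop}

\begin{proof}
Suppose that $Q$ does, and write $S=\fr A$ and $S'=\fr A'$.

\emph{Step 1: $Q$ has bounded size.} Since $G$ is not virtually cyclic, a finite set of vertices with boundedly many outgoing edges has bounded size. With Lemma \ref{reg}(c), this shows that $Q$ meets the edges in at most $n_0=n_0(N)$ segments. We take $m\ge2n_0+N+10$.

The enclosing set meets the faces in total Euclidean area $O(1/\ve)$. A component of $Q$ in a face that misses the edges contains the crossing of two strips of width at least $c\ve^{N+3}$. Hence $\fr Q$ has area $O(\ve^{-2N-7})$, and as many corners. By the choice of $\rho$, all the error terms from Lemma \ref{compete} in the next step total much less than $\gamma$.

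\emph{Step 2: at each corner of $Q$, the two arcs cross at an angle less than $\theta$.} Call a circle of $S\cap S'$ on $\fr Q$ \emph{short} if it bounds a disk of area less than $(1-\eta)N$ in $S$ or in $S'$. By Corollary \ref{disk}, a short circle bounds disks of area at most $(1+3\eta)N$ in both surfaces. Exchange these two disks, and add the two inequalities from Lemma \ref{compete}. The main terms cancel, so Lemma \ref{round} rules out a crossing of angle at least $\theta$ on a short circle.

Now let $R$ be the mod $2$ sum of $S\cap\fr Q$ and the disks in $S$ bounded by short circles. Define $R'\subset S'$ in the same way. Both are bounded by the circles of $\fr Q$ that are not short. Exchange $R$ and $R'$. Any sphere created contains two disjoint disks, each in $S$ or $S'$ and bounded by such a circle. So it has area at least $2(1-\eta)N$. Adding the two inequalities, we conclude as before.

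\emph{Step 3: the arcs at each corner are equally co-oriented.} Otherwise they bound a thin wedge of $Q$, which ends in a segment of an edge of length $O(\ve^m)$.

Consider any segment of $Q$ of length $O(\ve^j)$, where $N+4\le j\le m$, with one end on each surface. In each adjacent face, the arcs at its ends converge by at most $O(\ve^j)$, since they would otherwise cross in violation of Step 2. So (H) applies. The arcs are parallel, and they either cross or lead to another segment of $Q$, of length $O(\ve^{j-1})$.

At most $n_0$ segments are reached in this way. Let $o$ be the length of the longest. In the original positions, $A$ and $A'$ overlapped there by at least $o+\delta$. By (M), they overlapped at some neighboring pair of nodes by at least $10(o+\delta)$. In standard position that neighbor is a segment of $Q$ of length at least $10(o+\delta)-6\delta>o$, a contradiction.

\emph{Step 4.} By Steps 2 and 3, $\fr Q$ has no sharp corners. It meets the 2-skeleton, so it has a node, say on $S$, and it has at most $2n_0$ nodes in all. The surface $S$ does not cross $\fr Q$. By Lemma \ref{track}, $S$ follows a whole component of $\fr Q$. This contradicts Lemma \ref{reg}(a).
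\end{proof}

\section{Proof of Theorem \ref{action}}\label{pfaction}

\subsection{Define a level function}\label{levels}

Let $A_0$ be as in Lemma \ref{existence}. The \textbf{level} of a piece is
\[
\sup\{g(0):\text{it is a piece of }gA_0\}.
\]
Since $f$ is bounded below on $A_0$, the level of a piece exceeds the values of $f$ on it by at most a constant. Let $U_t$ be the union of the pieces of level at least $t$. By compactness, each piece of level $t$ belongs to a minimizer contained in $U_t$. Thus $U_t$ is a union of minimizers, and $gU_t=U_{g(t)}$.

For a closed set $Y$, let $\Fill(Y)$ be its union with the bounded components of its complement. Choose an invariant cell decomposition of $\X$ refining the triangulation and all the pieces. On its 3-cells define
\[
u(\kappa)=\sup\{t:\kappa\subset\Fill(U_t)\}\in[-\infty,\infty).
\]
This is less than $\infty$ because every point is joined to infinity by a ray on which $f$ is bounded above. The function $u$ is equivariant.

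Let $W_{\ge t}$, $W_{>t}$ and $\Pi_t$ be the unions of the closed 3-cells on which $u\ge t$, $u>t$ and $u=t$. By local finiteness, $W_{>t}=\Fill(\bigcup_{t'>t}U_{t'})$, and $W_{\ge t}$ is the union of $U_t$ with some components of its complement. Both are regions. Neither they nor their complements have bounded components, so their frontiers have no compact components.

The set $\{u>-\infty\}$ is the preimage of a nonempty set $\Omega\subset X$. By the boundary condition, $\Omega$ contains $\partial X$ or misses it. The closed surface $\fr\Omega$ has no sphere components, since they would lift to compact ones. Hence
\begin{equation}\label{pos}
e(\fr\Omega)\ge a(\fr\Omega)\ge0.
\end{equation}

\subsection{Count}\label{count}

The stabilizer $H_t$ of $t$ acts cocompactly on $\Pi_t$. Energy is a sum over open cells. So we may define $d_t$ to be $e(\fr W_{\ge t})-e(\fr W_{>t})$, summed over cells modulo $H_t$.

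\begin{lemma}\label{transport}
Summing over one value $t\in\R$ of $u$ from each $G$-orbit, we have $\sum_t d_t=e(\fr\Omega)$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a cell of dimension at most two. Let $t_-$ and $t_+$ be the least and greatest values of $u$ on the adjacent 3-cells, and suppose that $t_-<t_+$. The orbit of $\kappa$ contributes $e(\kappa)$ to $d_{t_+}$. It contributes $-e(\kappa)$ to $d_{t_-}$ unless $t_-=-\infty$, and it contributes nothing else. So only the cells of $\fr\Omega$ survive.
\end{proof}

\begin{prop}\label{step}
We have $d_t\le O(\eta)$. Moreover, $d_t\le O(\eta)-\gamma$ in each of the following cases.
\begin{enumerate}
\item[(i)] Some cluster contains a sharp corner of $\fr W_{\ge t}$ but none of $\fr W_{>t}$.
\item[(ii)] The surface $\fr W_{>t}$ has no sharp corners, and has a fold of $N+1$ segments contained in $\Pi_t$.
\end{enumerate}
\end{prop}

\begin{proof}
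First suppose that $H_t$ is trivial, so that $\Pi_t$ is compact. Choose minimizers $A_1,\dots,A_l\subset U_t$ that between them contain every piece of level $t$. Put
\[
W_0=W_{>t},\qquad W_j=\Fill(W_{j-1}\cup A_j).
\]
Then $W_l=W_{\ge t}$.

Fix $j$, and let $S=\fr A_j$. In passing from $W_{j-1}$ to $W_j$, the frontier gains a compact surface $R\subset S$ and loses a compact surface $R'\subset\fr W_{j-1}$. Let $T=(S-R)\cup R'$. This surface crosses itself only on the boundaries of newly filled components, which miss $\partial\X$. So Lemma \ref{compete} applies.

We claim that $T$ has no sphere $\Sigma$ of area at most $2N+1$. Neither $S$ nor $\fr W_{j-1}$ has a compact component, so $\Sigma$ would contain a curve of $\partial R$. Near this curve, $\Sigma$ separates the quadrant $A_j\cap W_{j-1}$ from the other three. The opposite quadrant lies in an unbounded component of $\X-W_j$, which misses $\Sigma$. So the first quadrant lies in the compact set bounded by $\Sigma$ mod $2$. The same is true of its whole component in the interior of $A_j\cap W_{j-1}$, since that interior misses $\Sigma$. This component contains a component of the interior of $A_j\cap A'$, for some minimizer $A'\subset W_{j-1}$. That contradicts Proposition \ref{pocket}.

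Lemma \ref{compete} now gives
\begin{equation}\label{one}
e(R)-e(R')\le\eta\,(a(R)+a(R')).
\end{equation}
Each 3-cell is added only once, so the areas on the right total $O(1)$ as $j$ varies. Summing gives $d_t\le O(\eta)$.

In case (i), take the first $j$ for which $\fr W_j$ has a sharp corner in the cluster. This corner lies on $\partial R$, and $T$ has the opposite corner, which is equally sharp. Lemma \ref{round} improves \eqref{one} by more than $\gamma$.

In case (ii), if some $W_j$ has a sharp corner near the fold, argue as in case (i). Otherwise the uncovered parts of the segments always continue across the strips, and so form narrower folds with the same number of segments. At some step one of these is covered all at once, so both its walls lie in $R'$. Tubing them together as in Lemma \ref{reg}(b) improves \eqref{one} by at least $1$.

\smallskip
Now suppose that $H_t\cong\Z$. Cut $\Pi_t$ along a compact transverse surface and its $L$-th translate, which we call the \emph{walls}. Let $\Pi^L$ be the compact part between them. Choose the $A_j$ to contain every piece of level $t$ that meets $\Pi^L$. Repeat the argument using only the part of $W_j-W_{j-1}$ in $\Pi^L$, and include its share of the walls in $R'$.

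The arrangement cuts the walls into a number of cells independent of $L$, and each is used once. So three costs total a constant independent of $L$: the energy of the walls, the cost of restoring the boundary condition near them, and the terms in Lemma \ref{compete} from spheres that meet them. All other small spheres are excluded as before.

What remains of $\Pi^L$ after the last step lies in components of $\X-U_t$ contained in $\Pi_t$. Adding it only removes frontier. Every component of the removed surface reaches the walls, so its energy is at least its area minus a constant.

In cases (i) and (ii), the improvements above occur at a definite proportion of the $L$ translates of the cluster or fold. (A fold that survives the last step contributes its area.) Dividing by $L$ and letting $L\to\infty$ completes the proof.
\end{proof}

\begin{cor}\label{smooth}
For small $\ve$, the following hold.
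\begin{enumerate}
\item[(a)] No $\fr W_{\ge t}$ or $\fr W_{>t}$ has a sharp corner.
\item[(b)] $\Omega=X$.
\item[(c)] Every fold of $\fr W_{\ge t}$ or $\fr W_{>t}$ contained in $\Pi_t$ has at most $N$ segments.
\end{enumerate}
\end{cor}

\begin{proof}
The sum in Lemma \ref{transport} has $O(1)$ terms, and $\eta\ll\gamma$. By \eqref{pos}, neither (i) nor (ii) can occur.

If a cluster contained a sharp corner for some $t$, then the largest such $t$ would give case (i). This proves (a).

By (a) and Lemma \ref{track}, if $\fr\Omega$ is nonempty then it has a node, so $e(\fr\Omega)\ge1$. But $\sum d_t\le O(\eta)$. This proves (b).

For folds of $\fr W_{>t}$, part (c) is the failure of (ii). A fold of $\fr W_{\ge t}$ in $\Pi_t$ lies inside $W_{\ge t}$. A minimizer in $U_t$ through one of its nodes is confined to its strips, and so has a fold with as many segments. Apply Lemma \ref{reg}(b).
\end{proof}

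\subsection{Build the lamination}\label{lam}

Let $W$ be one of the regions $W_{\ge t}$, $W_{>t}$. By Lemma \ref{track}, near each node $\fr W$ follows a minimizer contained in $W$ for $m-N-5$ steps. In particular, each curve of $\fr W$ on a tetrahedron $\sigma$ is followed by a normal disk lying in $W$. So distinct components of $\partial\sigma-W$ are not joined in $\sigma-W$. Replacing $\fr W$ by the normal surface with the same arcs therefore creates no compact component.

These normal surfaces are nested and equivariant. Along any edge $u$ is a step function, and the nodes at a jump from $t_-$ to $t_+$ are indexed by the regions between $W_{>t_-}$ and $W_{\ge t_+}$. Spread these nodes out in their order, leaving a gap between $W_{\ge t}$ and $W_{>t}$ for each value $t$ of $u$, and fill in with disjoint normal disks.

We obtain a co-oriented normal lamination $\Lambda$ of $X$, whose lifted leaves are noncompact. The levels define a continuous equivariant map $h\colon\X\to\R$. It is constant on leaves and on complementary regions, but is not locally constant along any leaf's neighborhood. In particular, each leaf and each complementary region has cyclic image in $G$.

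\begin{lemma}\label{plane}
For each $\ell$ there is $w=w(\ell)$, independent of $N$, with the following property. If $N>2w$ and $m$ is large in terms of $N$, then each loop in a lifted leaf that passes through at most $\ell$ normal disks lies in a disk of that leaf with at most $2w$ nodes.
\end{lemma}

\begin{proof}
Push the loop off $\partial\X$. Modulo $G$, it lies in one of finitely many balls $B$ in the interior of $\X$. Choose $w$ with $a(\partial B)\le w$ for all of them.

Suppose first that the loop lies on the frontier $S$ of a minimizer. By Corollary \ref{disk}, each curve of $S\cap\partial B$ bounds a disk in $S$ of area at most $2w$. Since $S$ has no compact component, the component of $S\cap B$ containing the loop lies in one of these disks. By Lemma \ref{reg}(c), that disk meets a number of normal disks bounded in terms of $N$. Lemma \ref{track} transfers it to the leaf of $\Lambda$.
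\end{proof}

\subsection{Extend the lamination to a foliation}\label{fillin}

The complement of $\Lambda$ consists of an $I$-bundle, formed by the parts between parallel disks, together with boundedly many other parts in each tetrahedron. The vertical boundary of the $I$-bundle thus has length bounded independently of $N$.

Call a component of the $I$-bundle a \emph{product} if its fibers run from the negative side of the complementary region to the positive side. The other components are folds, so by Corollary \ref{smooth}(c) they lift to compact sets. By Lemma \ref{plane}, the horizontal boundary curves of a fold bound disks of bounded size. Since the lifted leaves are noncompact, each horizontal side of the fold lies in one of these disks. So the folds have size bounded independently of $N$.

Let $\Gamma_0$ be the complement of $\Lambda$ and the products. It is a compact sutured manifold, from a finite list that is independent of $N$. Each component of $R_\pm(\Gamma_0)$ has cyclic image in $G$, so the kernel is normally generated by finitely many loops of bounded length. We now fix $N$ large enough that Lemma \ref{plane} applies to all the loops just mentioned. Then
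\begin{equation}\label{inj}
\text{a loop in $R_\pm(\Gamma_0)$ that is trivial in $X$ is trivial in its leaf.}
\end{equation}

Suppose that an annulus of the vertical boundary has inessential core. By \eqref{inj}, both its boundary curves bound disks in leaves. With the annulus, these disks bound a ball in $\X$. No leaf enters this ball, because lifted leaves are noncompact. So it is a copy of $D^2\times I$ in a complementary region.

Such balls are nested or disjoint. Assign each maximal one entirely to $\Gamma_0$ or entirely to the products, whichever lies just outside its annulus. This turns $\Gamma_0$ into a sutured manifold $\Gamma_1$ with no inessential vertical annulus.

By \eqref{inj}, $R_\pm(\Gamma_1)$ is $\pi_1$-injective in $X$. Its components therefore have cyclic fundamental group, and are disks and annuli. Also $\Gamma_1$ is irreducible, since a ball in $X$ contains no leaf. Hence $\Gamma_1$ is taut.

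Let $\Gamma_2$ be the union of $\Gamma_1$ and the compact products. By Theorem \ref{gabai}, $\Gamma_2$ is taut, and we foliate it as in that theorem. Each remaining product is an $I$-bundle over a noncompact surface, so any holonomy on its finitely many vertical annuli extends across it. We obtain a co-oriented foliation $\F$ of $X$, transverse to $\partial X$.

On $\partial X$, the leaves of $\Lambda$ cross the oriented edges positively, and the strips between them are foliated without Reeb annuli. So $\partial\F$ has no Reeb annuli. On a boundary plane its leaves lie in level sets of $h$, which is within bounded distance of the linear function $\tau$. So its slope is $\ker\tau$.

Finally, a closed leaf would separate $X$, and so would be a torus. It cannot be incompressible, because its fundamental group fixes its level. If it were compressible, Novikov's theorem would give a Reeb component. The map $h$ is constant on a lift of a Reeb component, so the component would lie in the closure of one complementary region. Its boundary torus misses the noncompact products, and the foliation of $\Gamma_2$ has no Reeb component. So $\F$ has no closed leaves, and Theorem \ref{action} is proved. \qed

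\section{Proof of Theorem \ref{main}}\label{pfmain}

Let $K$ be a positive L-space knot with exterior $X$ and fiber $F$. Put $G=\pi_1(X)$ and $k=2g(K)-1$.

\subsection{Construct the action}

\begin{lemma}\label{nielsen}
The group $G$ has an action as in Theorem \ref{action} with $\tau(\lambda)=k$ and $\tau(\mu)=-1$.
\end{lemma}

\begin{proof}
Give the interior of $F$ a cusped hyperbolic metric. By Nielsen's theorem, the Fuchsian action of $\pi_1(F)$ on the circle at infinity extends to $G=\pi_1(F)\rtimes\Z$. Since $H^2(G;\Z)=0$, this action lifts to $\R$.

Fuchsian actions attain equality in the Milnor--Wood inequality, so $\tau(\lambda)=k$ for a suitable orientation. The meridian fixes the cusp point, so $\tau(\mu)\in\Z$. Changing the lift by a homomorphism $G\to\Z$, we arrange that $\tau(\mu)=-1$.

A point stabilizer meets $\pi_1(F)$ in a cyclic group, with cyclic quotient. If it is not cyclic, it therefore contains a copy of $\Z^2$ on which $\tau=0$. Up to conjugacy, this subgroup is carried by $\partial X$ or by a JSJ torus, or else it contains a power of the fiber of a Seifert piece.

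Let $J$ be $K$ or one of its iterated companions, with meridian $\mu_J$ and longitude $\lambda_J$. Then $\lambda_J$ bounds a subsurface of $F$ that is a fiber for $J$, so $|\tau(\lambda_J)|=2g(J)-1\neq0$. This excludes the tori.

Next, $\mu_J$ commutes with $\lambda_J$, so it fixes a point of the circle, and $\tau(\mu_J)\in\Z$. By Theorem \ref{facts}(b), $\mu_J$ is a product of conjugates of $\mu$. Each of these moves every point of $\R$ downward, so $\tau(\mu_J)\ne0$.

By Theorem \ref{facts}(a),(b), a Seifert piece is the outermost piece of some $J$ that is a torus knot or a cable. Its fiber is $pq\,\mu_J+\lambda_J$. We have $pq>2g(J)-1$; for cables this follows from Theorem \ref{facts}(c). So $\tau$ does not vanish on the fiber.
\end{proof}

\subsection{Compute the Euler class}

\begin{prop}\label{euler}
The exterior $X$ carries a foliation $\F$ without closed leaves, whose boundary has slope $k$ and no Reeb annuli, with the following property. After an isotopy, $\partial F$ is transverse to $\partial\F$, and the tangencies of $F$ with $\F$ are $k$ saddles, all of the same sign.
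\end{prop}

\begin{proof}
Take $\F$ from Theorem \ref{action} and Lemma \ref{nielsen}. Then $\partial\F$ has a closed leaf in the class $b=k\mu+\lambda$. The leaf $L$ of $\F$ containing it is noncompact. Otherwise $\partial L$ would consist of coherently oriented copies of $b$, whereas $b$ has infinite order in $H_1(X)$.

Blow up $L$. This inserts an annulus $B\subset\partial X$ at the closed leaf. By shearing along a proper ray in $L$, we can choose the holonomy of $B$ freely, without changing the rest of $\partial\F$. Choose it to be inverse to the holonomy of the complementary annulus. Then a free orientation-reversing involution of $\partial X$ exchanges the two annuli and preserves the co-oriented foliation.

The foliation now extends over the mapping cylinder $M$ of the quotient map. This is the twisted $I$-bundle over the Klein bottle, with rational longitude $b$. The resulting foliation of $Z=X\cup M$ is taut, because a closed leaf would meet $\partial X$.

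Let $K'$ be the $(2,2k+1)$-cable of $K$. Filling its cable space along the slope $4k$, which has distance two from the cabling slope, gives $M$ with rational longitude $b$. The Dehn twist along $b$ extends over $M$, so $Z=S^3_{4k}(K')$. In $H_1(Z)=\Z/4k$, the class $\mu$ has order $2k$, and $b=k\mu$.

By Theorem \ref{facts}(c), $K'$ is a positive L-space knot, and $2g(K')-1=4k+1$. So $\dim\widehat{HF}(Z)=4k+2$ by Theorem \ref{facts}(d). Exactly one $\mathrm{Spin}^c$ structure therefore has $\dim\widehat{HF}>1$, and by symmetry it is self-conjugate. By Theorem \ref{red}, the Euler class of our foliation of $Z$ vanishes.

Isotope $F$ so that $\partial F$ is transverse to $\partial\F$ and its only tangencies are $s_+$ positive and $s_-$ negative saddles. Then $s_++s_-=-\chi(F)=k$.

Trivialize the tangent planes along $\partial X$ by the direction of $\partial\F$. The relative Euler class in $X$ is dual to $\pm(s_+-s_-)\mu$. The relative Euler class in $M$ vanishes on the annular leaf bounded by $\partial B$. So its dual in $H_1(M)=\Z\oplus\Z/2$ is torsion, hence a multiple of $b$.

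The two classes sum to zero in $H_1(Z)$, so $k$ divides $s_+-s_-$. This number is odd and has absolute value at most $k$. Therefore $s_+=0$ or $s_-=0$.
\end{proof}

\subsection{Shear the foliation}

\begin{prop}\label{shear}
For every rational $r$ with $0<r<k$, the exterior $X$ carries a taut foliation whose boundary consists of closed curves of slope $r$.
\end{prop}

\begin{proof}
Take $\F$ and $F$ as in Proposition \ref{euler}. Blow up the leaves through the saddles, inserting product foliations. Arrange that the saddles lie on distinct interior leaves of these products, and that away from the saddles $F$ is vertical in them.

Orient the singular foliation $\F|_F$ so that it enters along $\partial F$. Finitely many entering leaves are separatrices; call their initial points \textbf{barriers}. Because of the blow-up, no other entering leaf accumulates on a saddle.

\emph{Step 1: shearing along one fiber.} Let $\ell$ be an entering leaf that is not a separatrix. Its limit set $\omega$ contains no saddle and misses $\ell$. The completed component of $F-\omega$ containing $\ell$ consists of a compact part and finitely many spikes. As $\ell$ approaches $\omega$, it either runs out a spike or spirals onto a closed leaf. In both cases the nearby leaves do the same, and sweep out a strip $I\times[0,\infty)$ whose width tends to zero.

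A homeomorphism of $I$ fixing its endpoints therefore extends to a homeomorphism of $F$. The extension preserves $\F|_F$, is the identity off the strip, and is isotopic to the identity. Composing such maps, we can extend any homeomorphism of $\partial F$ that is isotopic to the identity relative to a neighborhood of the barriers. Cutting along $F$ and regluing by the extension gives a new foliation of $X$.

\emph{Step 2: shearing along many fibers.} Take nearby parallel copies $F_1,\dots,F_n$ of $F$, and identify their boundaries along the leaves of $\partial\F$. Let $B_i\subset\R$ be the lifted set of barriers of $F_i$. Thanks to the blow-up, barriers neither appear nor disappear as $i$ varies. Since the saddles all have the same sign, the barriers all move strictly in the same direction. Orient $\R$ so that they increase.

Regluing along the $F_i$ composes the return map of $\partial\F$ with $g_n\cdots g_1$. Here $g_i$ is any increasing homeomorphism of $\R$ that commutes with $x\mapsto x+1$ and is the identity near $B_i$.

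We claim that every such periodic homeomorphism $H$ with $H(x)<x$ for all $x$ is a product of this form. This is clear if there are no barriers. Otherwise put $H_i=g_i\cdots g_1$ and $Y_i=H_i^{-1}(B_i)$, so that $Y_1=B_1$ and $Y_{i+1}=H_i^{-1}(B_{i+1})$.

By choosing $g_i$, we can make $Y_{i+1}$ any periodic configuration in which each point lies strictly between its position in $Y_i$ and the next point of $Y_i$. We can also prescribe $H_i$ near $Y_{i+1}$. Fix the first and last copies of $F$. Each point of $H^{-1}(B_n)$ lies ahead of the corresponding point of $B_1$. So with enough intermediate copies we can arrange that $Y_n=H^{-1}(B_n)$ and that $H_{n-1}=H$ near $Y_n$. Then $g_n=HH_{n-1}^{-1}$ is allowed, and the claim follows.

\emph{Step 3: the slopes obtained.} We can thus replace the lifted return map $\phi$ of $\partial\F$ by any periodic homeomorphism lying strictly below it. If $s<\tau(\phi)$, then one such homeomorphism is conjugate to translation by $s$. Indeed, for large $n$ the coordinate $\psi=\frac1n\sum_{i<n}\phi^i$ satisfies
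\[
\psi(\phi(x))-\psi(x)=\frac{\phi^n(x)-x}{n}>s .
\]
Up to sign, the translation number of the return map is the reciprocal of the boundary slope. So we obtain foliations with closed boundary curves of slope $r$, either for all rational $1/r>1/k$ or for all rational $1/r<1/k$.

Every point at which we reglued is joined to $\partial X$ within its new leaf. A closed leaf would therefore be a closed leaf of $\F$, and there are none. So these foliations are taut, and they remain taut after Dehn filling. The second alternative would give a taut foliation of $S^3$, at $1/r=0$. Hence the first alternative holds.
\end{proof}

\subsection{Finale}

\begin{proof}[Proof of Theorem \ref{main}]
Large surgeries on $K$ are L-spaces, so Theorem \ref{red} excludes the second alternative of Theorem \ref{roberts}. That theorem therefore realizes every rational $r<1$. Proposition \ref{shear} realizes every rational $r$ with $0<r<2g(K)-1$. Capping off the boundary curves with meridian disks gives a taut foliation of $S^3_r(K)$ transverse to the core.
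\end{proof}

\end{document}
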